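\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bE}{\mathbf{E}}
\DeclareMathOperator{\diverg}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator*{\osc}{osc}
\numberwithin{equation}{section}

\title{\bf The optimal smallness condition for elliptic systems\\ with natural growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $u$ be a weak solution, bounded by $M$, of an elliptic system
\[
-\diverg a(\,\cdot\,,u,Du)=b(\,\cdot\,,u,Du)\qquad\text{in }\Omega\subset\R^n
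\]
with ellipticity constant $\nu$ and with $|b|\le L+L_2|Du|^2$. The partial regularity theory for such systems, in the interior and at the boundary, requires $2L_2M<\nu$, while $L_2M<\nu$ is enough for diagonal systems. We determine the optimal constant in every dimension. For $n\ge3$ the factor $2$ cannot be lowered: partial regularity still holds if $2L_2M=\nu$, but for each $\kappa>\frac12$ there is a smooth system with $L_2M\le\kappa\nu$ and a solution with constant boundary values which is discontinuous at every point of $\overline\Omega$. For $n=2$ the factor $2$ can be dropped: $L_2M<\nu$ implies H\"older continuity up to the boundary, even for measurable non-diagonal coefficients. The same holds for systems with $n$-growth in dimension $n$.

\medskip
\emph{Mathematics Subject Classification (2020):} 35J47, 35J57, 35B65
\end{abstract}

\section{Introduction}

This paper deals with bounded weak solutions $u\in W^{1,2}(\Omega,\R^N)\cap L^\infty(\Omega,\R^N)$ of elliptic systems
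\begin{equation}\label{sys}
-\diverg a(\,\cdot\,,u,Du)=b(\,\cdot\,,u,Du)\qquad\text{in }\Omega ,
\end{equation}
where $\Omega\subset\R^n$ is a bounded domain, the coefficients $a$ have ellipticity constant $\nu$, and the inhomogeneity has natural growth, $|b(x,u,z)|\le L+L_2|z|^2$. The precise conditions (H1)--(H3) and (B) are listed in Section~\ref{sec-not}. A point of $\overline\Omega$ is called regular if $Du$ is continuous in a relative neighborhood of it, and the remaining points form the singular set $\Sing_{Du}(\overline\Omega)$. The existence of regular points depends on the size of the solution. If $\|u\|_{L^\infty}\le M$, the relevant scale invariant quantity is $L_2M/\nu$, and we ask how large it may be.

For diagonal systems the answer is classical. By the work of Hildebrandt and Widman \cite{HW75,HW77} and of Wiegner \cite{W76}, the condition
\begin{equation}\label{one}
L_2M<\nu
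\end{equation}
implies H\"older continuity. The constant is optimal, because weakly harmonic maps into a sphere have $L_2M=\nu$, and Rivi\`ere \cite{R95} showed that for $n=3$ they can be discontinuous everywhere. The regularity proofs rely on the maximum principle and on the theory of scalar equations.

These tools are not available for general systems. Giaquinta and Giusti \cite{GG78} proved regularity almost everywhere for quasilinear systems under the stronger condition
\begin{equation}\label{half}
2L_2M<\nu ,
\end{equation}
and this has remained the standard hypothesis. It is used in the interior theory for nonlinear systems \cite{GM79,DG00}, in the characterization of regular boundary points \cite{G02}, and in the estimates for the dimension of the singular set \cite{M03}. Building on \cite{DKM07}, Beck \cite{B10} proved under \eqref{half} that $\mathcal H^{n-1}$-almost every boundary point is regular if $n\le4$ and the H\"older exponent of the data is at least $\frac12$. For special classes of systems, regularity has also been derived from Liouville theorems \cite{W82,Me84}. The one-sided weakening of \eqref{one} is insufficient for non-diagonal systems even in the critical dimension \cite{BF13}. Whether \eqref{half} can be replaced by \eqref{one} is a long-standing question; see for instance the introduction of \cite{S16}.

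We answer this question, and the answer depends on the dimension. Our main result shows that for $n\ge3$ there may be no regular point at all, in the interior or at the boundary, as soon as the factor $2$ in \eqref{half} is lowered. In the two following theorems we normalize $\nu=M=1$.

\begin{theorem}\label{thm-every}
Let $n\ge3$ and $\kappa>\frac12$. There exist $N=N(n)$ and a smooth family $A(u)$, $u\in\R^N$, of linear maps of $\R^{N\times n}$, bounded together with all derivatives and satisfying $A(u)z\cdot z=|z|^2$, with the following property. For every bounded domain $\Omega\subset\R^n$ there are $b\in C^\infty(\R^n\times\R^{N\times n},\R^N)$ with
\[
|b(x,z)|\le 1+\kappa|z|^2 ,
\]
a constant $q_0\in\R^N$, and a weak solution $u\in q_0+W^{1,2}_0(\Omega,\R^N)$ of
\[
-\diverg\big(A(u)Du\big)=b(x,Du)\qquad\text{in }\Omega
\]
such that $|u|\le1$ and the essential oscillation of $u$ on every ball contained in $\Omega$ is at least $1$. In particular, $u$ is discontinuous at every point of $\overline\Omega$.
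\end{theorem}

The principal part in this example is not symmetric, and no uniform bounds on the derivatives of $b$ are asserted. Neither feature is responsible for the failure of almost everywhere regularity:

\begin{theorem}\label{thm-K}
Let $n\ge3$, $N=n+1$ and $\kappa>\frac12$. There exist a smooth family of symmetric linear maps $A(u)$ of $\R^{N\times n}$ and a smooth map $f\colon\R^N\to\R^N$, with $A-I$ and $f$ compactly supported and
\[
A(u)z\cdot z\ge|z|^2,\qquad |f(u)|\le\kappa ,
\]
which have the following property. For every bounded domain $\Omega\subset\R^n$ and every compact nowhere dense set $K\subset\overline\Omega$ there are $g\in C_c^\infty(\R^n,\R^N)$ and a weak solution of
\begin{equation}\label{sysK}
-\diverg\big(A(u)Du\big)=f(u)|Du|^2+g(x)\qquad\text{in }\Omega
\end{equation}
with constant boundary values and $|u|\le1$, which is smooth in $\overline\Omega\setminus K$ and discontinuous at every point of $K$.
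\end{theorem}

Here $K$ may contain all of $\partial\Omega$ and may fill $\Omega$ up to a set of arbitrarily small measure. Thus the constant in \eqref{half} is optimal both in the interior results of \cite{GG78,GM79} and, for $n=3,4$, in the boundary result of \cite{B10}. The borderline case belongs to the regular side:

\begin{theorem}\label{thm-end}
Let $n\ge2$ and let $u$ be a weak solution of \eqref{sys} under the assumptions (H1)--(H3) and (B), with $\|u\|_{L^\infty}\le M$. If $2L_2M\le\nu$, or more generally if
\begin{equation}\label{endcond}
2L_2M\le\nu\Big(1+\frac{\nu}{1600\,L}\Big),
\end{equation}
then $Du$ is locally H\"older continuous in an open subset of $\Omega$ of full measure.
\end{theorem}

Consequently, for $n\ge3$ the condition $L_2M\le\kappa\nu$ guarantees almost everywhere regularity for all systems of this class if and only if $\kappa\le\frac12$. In the plane, on the contrary, the diagonal condition \eqref{one} is the right one for all systems. This holds more generally whenever the growth exponent equals the dimension, and it requires only the growth and coercivity condition (C) of Section~\ref{sec-not}.

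\begin{theorem}\label{thm-crit}
Let $n\ge2$ and let $u\in W^{1,n}(\Omega,\R^N)$ be a weak solution of \eqref{sys} under the assumption (C), with $\|u\|_{L^\infty}\le M$ and $L_2M<\nu$. Then $u$ is locally H\"older continuous in $\Omega$, with an exponent depending only on the structure constants. If $\Omega$ is a Lipschitz domain and $u\in u_0+W^{1,n}_0(\Omega,\R^N)$ for a Lipschitz map $u_0$, then $u$ is H\"older continuous in $\overline\Omega$.
\end{theorem}

\begin{corollary}\label{cor-2d}
Let $\Omega\subset\R^2$ be of class $C^{1,\alpha}$, let $u_0\in C^{1,\alpha}(\overline\Omega,\R^N)$, and let $u\in u_0+W^{1,2}_0(\Omega,\R^N)$ be a weak solution of \eqref{sys} under the assumptions (H1)--(H3) and (B), with $\|u\|_{L^\infty}\le M$. If $L_2M<\nu$, then $u\in C^{1,\alpha}(\overline\Omega,\R^N)$.
\end{corollary}

In the plane this constant cannot be increased, by Frehse's example \cite{F73}; see Section~\ref{sec-ext}, where we also list the cases that remain open.

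\subsection*{Strategy of the proofs:}

\emph{The factor 2:} Suppose that an entire solution of finite energy, with $|b|\le L_2|Du|^2$, tends to a constant $q$ at infinity. Testing with $u-q$ gives $\nu\int|Du|^2\le L_2\int|u-q|\,|Du|^2$. If $2L_2M$ is slightly larger than $\nu$, this is possible provided that $|q|$ is close to $M$ and most of the energy sits where $u$ is close to $-q$. We show that for $n\ge3$ this integral inequality is essentially the only obstruction. The pointwise energy balance can be restored by adjoining components of small amplitude whose flux is large and divergence free. We call the resulting entire solutions bubbles.

\emph{Insertion of bubbles:} Since $n\ge3$, a concentrated bubble has small energy. Disjoint bubbles accumulating at $K$ prove Theorem~\ref{thm-K}. Here we read off the coefficients from a prescribed flux and express them as functions of $u$, two devices familiar from \cite{So84} and \cite{GMi68}. For Theorem~\ref{thm-every} we insert bubbles into each other. The general plan of inserting concentrated pieces on a dense set is that of \cite{R95}. We use a principal part whose nonlinear terms are Jacobians, so that the operator does not see the value at which a bubble is attached.

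\emph{The borderline case:} For $2L_2M=\nu$ the usual test function $u-p$ loses control of the energy only where $u$ is near $-p$. A small correction near that point restores the Caccioppoli inequality.

\emph{The critical dimension:} We prove a hole-filling inequality in the sense of Widman \cite{Wi71}. On a small ball where it fails, the integral of $b$ is comparable to the energy and makes an obtuse angle with the mean value of $u$. A covering argument shows that any quantitative bound of this kind, valid for all such balls, improves by a fixed amount. Hence no such ball exists. The argument shifts the center of the target ball, as is done for diagonal systems in \cite{W76,HW77}, but it uses no maximum principle.

\section{Structure conditions and notation}\label{sec-not}

Let $0<\nu\le L$, $L_2,M>0$ and $\alpha\in(0,1)$. In the quadratic case we use the following standard conditions on $a\colon\Omega\times\R^N\times\R^{N\times n}\to\R^{N\times n}$ and $b\colon\Omega\times\R^N\times\R^{N\times n}\to\R^N$:
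\begin{itemize}
\item[\bf(H1)] $a$ is differentiable in $z$, $D_za$ is continuous in $(x,u,z)$, and $|a|\le L(1+|z|)$, $|D_za|\le L$;
\item[\bf(H2)] $D_za(x,u,z)\lambda\cdot\lambda\ge\nu|\lambda|^2$ for all $\lambda\in\R^{N\times n}$;
\item[\bf(H3)] $|a(x,u,z)-a(\bar x,\bar u,z)|\le L(1+|z|)\min\{1,(|x-\bar x|+|u-\bar u|)^\alpha\}$;
\item[\bf(B)] $b$ is a Carath\'eodory map, and $|b(x,u,z)|\le L+L_2|z|^2$ for $|u|\le M$.
\end{itemize}
The systems in Theorems~\ref{thm-every} and~\ref{thm-K} satisfy these conditions for every $\alpha$, with $\nu=M=1$, $L_2=\kappa$ and $L$ large. In Theorem~\ref{thm-crit} we assume instead:
\begin{itemize}
\item[\bf(C)] $a$ and $b$ are Carath\'eodory maps, and for $|u|\le M$
\[
a(x,u,z)\cdot z\ge\nu|z|^n-L,\qquad |a(x,u,z)|\le L(1+|z|^{n-1}),\qquad |b(x,u,z)|\le L+L_2|z|^n .
\]
\end{itemize}

\emph{Weak solutions:} These are maps $u\in W^{1,p}\cap L^\infty(\Omega,\R^N)$ with $\int a(x,u,Du)\cdot D\varphi\,dx=\int b(x,u,Du)\cdot\varphi\,dx$ for all $\varphi\in W_0^{1,p}\cap L^\infty(\Omega,\R^N)$. Here $p=2$, except under (C), where $p=n$. Discontinuity always refers to every representative of $u$.

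\emph{Matrices:} Vectors and elements of $\R^{N\times n}$ carry the Euclidean norm and inner product, and $\diverg$ acts on rows.

\emph{Balls and mean values:} We write $B_r(x)$ for open balls, $B_r=B_r(0)$, and $tB$ for the ball concentric with $B$ whose radius is multiplied by $t$. The Lebesgue mean value of $v$ over $X$ is $(v)_X=\fint_Xv\,dx$, and $(v)_{x,r}=(v)_{B_r(x)}$.

\section{Entire solutions of finite energy}\label{sec-bubble}

In this section and the next one we assume $n\ge3$. The first lemma constructs the components of a bubble which have large amplitude. They run along a prescribed curve.

\begin{lemma}\label{lem-curve}
Let $k>0$, let $e\in\R^d$ be a unit vector, and let $E\in\R^{d\times d}$ satisfy $Ew\cdot w=|w|^2$ for all $w\in\R^d$. Let $c\colon[0,\ell]\to\R^d$ be a smooth curve, parametrized by arc length, with
\begin{equation}\label{curve}
c(s)=s\,\frac{E^{-1}e}{|E^{-1}e|}\quad\text{near }s=0,\qquad\qquad e\cdot c(\ell)>\frac1k .
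\end{equation}
Then there are smooth maps $\gamma\colon\R^n\to\R^d$, $\Sigma\colon\R^n\to\R^{d\times n}$, $S\colon\R^n\to\R^{n\times n}$ and a radius $R$ such that:
\begin{itemize}
\item[(i)] $\gamma(x)=c(\lambda(|x|^{2-n}))$ for a nondecreasing function $\lambda$, and $\gamma(0)=c(\ell)$;
\item[(ii)] $\gamma=|x|^{2-n}E^{-1}e$, $\Sigma=ED\gamma$ and $S=0$ outside a compact subset of $B_R$;
\item[(iii)] $|\diverg\Sigma|\le k|D\gamma|^2$, $\diverg S=0$ and $\tr S=\Sigma\cdot D\gamma-|D\gamma|^2$ in $\R^n$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $p\in C_c^\infty((0,\ell))$ with $p\ge0$ and $\int p=1$, supported where $e\cdot c>1/k$, and put $m(s)=\int_s^\ell p$. Then
\[
I_0:=\int_0^\ell m\;e\cdot c'\,ds=\int_0^\ell p\;e\cdot c\,ds>\frac1k=\int_0^\ell\frac pk\,ds .
\]
Because the inequality is strict, we can add to $p/k$ a positive function of integral $I_0-1/k$ so as to obtain a smooth $v\colon[0,\ell)\to(0,\infty)$ with
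\[
v\ge\frac pk,\qquad\int_0^\ell v\,ds=I_0,\qquad v=|E^{-1}e|\ \text{ near }0,\qquad v(s)=(\ell-s)\log^2(\ell-s)\ \text{ near }\ell .
\]
Set $v(\ell)=0$. The solution of $\lambda'=v(\lambda)$, $\lambda(0)=0$, reaches $\ell$ at a finite time $T$, and $\lambda(t)=\ell-\exp(-1/(T-t))$ shortly before. It therefore extends smoothly by $\lambda=\ell$ for $t\ge T$. With $t=t(x)=|x|^{2-n}$ we define
\[
\gamma=c(\lambda(t)),\qquad\Sigma=m(\lambda(t))\,e\otimes Dt .
\]
Near the origin $\gamma=c(\ell)$ and $\Sigma=0$, so both maps are smooth. For small $t$ we have $\gamma=tE^{-1}e$ and $\Sigma=e\otimes Dt=ED\gamma$. Omitting the argument $\lambda(t)$ and using $\Delta t=0$, we find
\[
D\gamma=v\,c'\otimes Dt,\qquad |\diverg\Sigma|=p\,v\,|Dt|^2\le k\,v^2|Dt|^2=k|D\gamma|^2 .
\]
The function $F:=\Sigma\cdot D\gamma-|D\gamma|^2=(m\,e\cdot c'-v)\,v\,|Dt|^2$ is smooth and radial. It vanishes near the origin, and also near infinity because $ED\gamma\cdot D\gamma=|D\gamma|^2$. The image of the measure $|Dt|^2dx$ under $t$ is a constant multiple $c_n\,dt$ of Lebesgue measure. Hence
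\[
\int_{\R^n}F\,dx=c_n\int_0^\ell(m\,e\cdot c'-v)\,ds=0 .
\]
The vector field $X(x)=x|x|^{-n}\int_0^{|x|}F(r)r^{n-1}dr$ is thus smooth and compactly supported, and $\diverg X=F$. The matrix with entries
\[
S^a_i=\frac1{n-1}\big(\delta_{ai}\diverg X-\partial_aX_i\big)
\]
satisfies $\sum_i\partial_iS^a_i=0$ and $\tr S=F$. Any sufficiently large $R$ now has the required property.
\end{proof}

The matrix $S$ serves as the flux of $n$ further components of small amplitude.

\begin{corollary}\label{cor-flux}
In the situation of Lemma~\ref{lem-curve}, let $\xi_0\in C^\infty(\R^n,\R^n)$ satisfy $\xi_0(x)=x$ in $B_R$ and $\Delta\xi_0=0$ outside $B_{2R}$. Put
\[
y=(\gamma,\eps\xi_0),\qquad\sigma=\big(\Sigma,\ \eps D\xi_0-\eps^{-1}S\big),\qquad\tau=\sigma-(ED\gamma,\eps D\xi_0).
\]
Then $Dy$ vanishes nowhere and has rank $n$ in $B_R$, and $\tau$ has compact support in $B_R$. For all sufficiently small $\eps>0$,
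\[
\tau\cdot Dy=0\qquad\text{and}\qquad|\diverg\sigma|\le k|Dy|^2\qquad\text{in }\R^n .
\]
\end{corollary}

\begin{proof}
The first assertions follow from (ii). Since $D\xi_0=I$ on the support of $S$, (iii) gives $\tau\cdot Dy=\Sigma\cdot D\gamma-|D\gamma|^2-\tr S=0$. Moreover $\diverg\sigma=(\diverg\Sigma,\eps\Delta\xi_0)$. The first entry is supported in $B_R$ and is controlled by (iii). The second is supported in $\overline B_{2R}\setminus B_R$, where $|D\gamma|$ has a positive lower bound.
\end{proof}

\section{The proofs of Theorems~\ref{thm-every} and~\ref{thm-K}}

We may assume $\kappa<1$, and we fix $k$ with $\frac12<k<\kappa$.

\subsection{Prescribed singular sets}

\begin{proof}[Proof of Theorem~\ref{thm-K}]
Choose $\ell\in(1/k,2)$ and apply Lemma~\ref{lem-curve} with $d=1$, $E=e=1$ and $c(s)=s$. In Corollary~\ref{cor-flux} take $\xi_0(x)=h(|x|)x$, where $h$ is smooth and positive, $h(r)=1$ for $r\le R$, and $h(r)=r^{-n}$ for $r\ge2R$. Let $\eps$ be so small that, in addition, $\ell^2/4+\eps^2\|\xi_0\|_\infty^2\le1$. For $q=(-\ell/2,0)\in\R^{n+1}$ we then have
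\begin{equation}\label{range}
|q+\theta y(x)|\le1\qquad\text{for all }x\in\R^n,\ \theta\in[0,1].
\end{equation}

\emph{The coefficients.} Let $\delta=1-k/\kappa$. Regarding $\tau$ and $Dy$ as vectors in $\R^{N\times n}$, we set
\[
A_0=I+\frac{\tau\otimes Dy+Dy\otimes\tau+\delta^{-1}\tau\otimes\tau}{|Dy|^2},\qquad f_0=-\frac{\diverg\sigma}{|Dy|^2}.
\]
The map $A_0(x)$ is symmetric, and $A_0\ge(1-\delta)I$ by Young's inequality. Since $\tau\cdot Dy=0$, we have $A_0Dy=Dy+\tau=\sigma$. Furthermore $|f_0|\le k$, and $(A_0,f_0)=(I,0)$ outside $B_{2R}$.

We have $\gamma\ge R^{2-n}$ in $B_R$ and $\gamma=|x|^{2-n}$ outside $B_R$. Together with the form of $\xi_0$ this shows that $y$ is an injective immersion. It is proper as a map into the half-space $\{w_1>0\}$, and hence it is an embedding. Let $\pi$ be a smooth map from a tubular neighborhood of its image to $\R^n$ with $\pi\circ y=\mathrm{id}$. Choose a cut-off function $\chi$ with values in $[0,1]$ which equals $1$ on $y(\overline B_{2R})$ and has compact support in the intersection of that neighborhood with $\{w_1>(3R)^{2-n}\}$. Define
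\[
A(q+w)=I+\chi(w)\big(A_0(\pi(w))-I\big),\qquad f(q+w)=\chi(w)f_0(\pi(w)).
\]
Then $A$ is symmetric, $A\ge(1-\delta)I$ and $|f|\le k$. The map $q+y$ and all its translates and dilates solve \eqref{sysK} with $g=0$.

\emph{The solution.} We may assume $K\ne\emptyset$. As $K\subset\overline\Omega$ is nowhere dense, for each $i\in\N$ there is a finite subset of $\Omega\setminus K$ at Hausdorff distance less than $1/i$ from $K$. The union $\{x_j\}$ of these sets has $K$ as its set of accumulation points. Choose disjoint balls $B_{\rho_j}(x_j)\subset\Omega\setminus K$ with $\rho_j\to0$, and $\eta_j\in C_c^\infty(B_{\rho_j}(x_j),[0,1])$ with $\eta_j=1$ on $B_{\rho_j/2}(x_j)$. For $0<r_j<\rho_j/(6R)$ put
\[
y_j(x)=\eta_j(x)\,y\Big(\frac{x-x_j}{r_j}\Big).
\]
Outside $B_{\rho_j/2}(x_j)$ the first component of $y_j$ is smaller than $(3R)^{2-n}$, so that $A(q+y_j)=I$ and $f(q+y_j)=0$ there. Thus $q+y_j$ solves \eqref{sysK} with the smooth function $g_j$ which vanishes in $B_{\rho_j/2}(x_j)$ and equals $-\Delta y_j$ elsewhere.

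As $r_j\to0$ we have $g_j\to0$ in $C^\infty$. Also $y_j\to0$ in $W^{1,2}$, because $Dy\in L^2(\R^n)$ and $n\ge3$. Fix $r_j$ with $\|y_j\|_{W^{1,2}}+\|g_j\|_{C^j}\le2^{-j}$, and set $u=q+\sum_jy_j$ and $g=\sum_jg_j$. The supports are disjoint, so the partial sums are classical solutions, and they are bounded by $1$ in view of \eqref{range}. They converge in $W^{1,2}$. Hence $u\in q+W_0^{1,2}(\Omega,\R^N)$ is a weak solution. The sum is locally finite away from $K$. Every neighborhood of a point of $K$ contains one of the balls, and on it the oscillation of $u$ is at least $\ell>1$.

Finally we divide $A$, $f$ and $g$ by $1-\delta=k/\kappa$, which gives $A\ge I$ and $|f|\le\kappa$. By a convex interpolation with $I$ outside the unit ball of $\R^N$ we make $A-I$ compactly supported again.
\end{proof}

\subsection{A principal part with Jacobian structure}

To nest bubbles we need a single operator and an open set of values $\mathcal U$ such that a bubble with range in $\mathcal U$ can be attached at each point of $\mathcal U$. Fix small numbers $\delta,\beta>0$ with
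\begin{equation}\label{deltabeta}
2(1-2\delta)\cos2\beta>\frac1k .
\end{equation}
Denote by $\mathrm{Rot}_\theta$ the rotation of $\R^2$ through the angle $\theta$, and put
\[
\mathcal A=\{w\in\R^2:1-2\delta<|w|<1-\delta\},\qquad E=I+\cot\beta\,\mathrm{Rot}_{\pi/2}.
\]
Then $Ew\cdot w=|w|^2$ and $E^{-1}=\sin\beta\,\mathrm{Rot}_{\beta-\pi/2}$. The skew part of $E$ allows a curve as in \eqref{curve} to enter the annulus from either boundary circle.

\begin{lemma}\label{lem-finite}
There are finitely many pairs $(e,c)$ satisfying \eqref{curve} such that for every $w\in\mathcal A$ one of them satisfies $w+c([0,\ell])\subset\mathcal A$.
\end{lemma}

\begin{proof}
Let $w_0\in\overline{\mathcal A}$ and $p=w_0/|w_0|$. If $|w_0|\ge1-\frac32\delta$ we take $e=-p$, which gives $E^{-1}e\cdot p=-\sin^2\beta$. Otherwise we take $e=-\mathrm{Rot}_{-2\beta}\,p$, which gives $E^{-1}e\cdot p=\sin^2\beta$. Since $\mathcal A$ is open and connected, there is a smooth curve $c$, parametrized by arc length and starting from $0$ with a short segment in the direction of $E^{-1}e$, such that
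\[
w_0+c((0,\ell])\subset\mathcal A,\qquad w_0+c(\ell)=-(1-\tfrac32\delta)\,p .
\]
By \eqref{deltabeta} it satisfies \eqref{curve}. For all $w\in\mathcal A$ close to $w_0$ we have $w+c([0,\ell])\subset\mathcal A$. Indeed, on a short initial interval $|w+c(s)|$ is monotone and moves away from the boundary circle nearest to $w_0$, and on the rest of the curve the inclusion follows by compactness. The lemma follows because $\overline{\mathcal A}$ is compact.
\end{proof}

Let $\mathcal Z$ be the Euclidean space of arrays $\zeta=(\zeta^{ab}_{ij})$, $1\le a,b\le n+2$, $1\le i,j\le n$, with
\[
\zeta^{ab}_{ij}=\zeta^{ba}_{ij}=-\zeta^{ab}_{ji}.
\]
They act on $Z\in\R^{(n+2)\times n}$ by $(\zeta Z)^a_i=\sum_{b,j}\zeta^{ab}_{ij}Z^b_j$, and the symmetries give $\zeta Z\cdot Z=0$.

\begin{lemma}\label{lem-alg}
If $Z$ has rank $n$, then $\zeta\mapsto\zeta Z$ maps $\mathcal Z$ onto the orthogonal complement of $Z$.
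\end{lemma}

\begin{proof}
Let $W$ be orthogonal to the range. Using $\zeta^{ab}_{ij}=l_al_b\,\omega_{ij}$ with $l\in\R^{n+2}$ and $\omega$ skew, we see that $W^Tl$ and $Z^Tl$ are linearly dependent for every $l$. So $W^Tl=\phi(l)Z^Tl$ with a scalar $\phi(l)$ whenever $Z^Tl\neq0$. If $Z^Tl_1$ and $Z^Tl_2$ are independent, then $\phi(l_1)=\phi(l_1+l_2)=\phi(l_2)$. Since the rank of $Z$ is at least two, $\phi$ is constant. Hence $W$ is a multiple of $Z$.
\end{proof}

We identify $\R^2\times\R^n\times\mathcal Z$ with $\R^N$ and write $u=(\gamma,\xi,\zeta)=(y,\zeta)$ with $y\in\R^{n+2}$. Accordingly we split $z\in\R^{N\times n}$ as $(z_y,z_\zeta)$. With $\bE=\mathrm{diag}(E,I,I)$ and a large constant $\Lambda$, we define
\begin{equation}\label{defA}
A(u)z=\bE z+(\Lambda\,\zeta z_y,\,0).
\end{equation}
Then $A(u)z\cdot z=|z|^2$. Since $\zeta$ is skew in its lower indices,
\[
P(u):=-\diverg\big(A(u)Du\big)=-\bE\Delta u-Q(Du,Du),
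\]
where $Q$ is a symmetric bilinear map with constant coefficients. The $y$-components of $Q(Du,Du)$ are $\Lambda\sum_{b,i,j}\partial_i\zeta^{ab}_{ij}\,\partial_jy^b$, and its other components are zero. We shall use two consequences: $P(u)$ does not change when a constant is added to $u$, and $Q(z,z)=0$ if $z$ has rank one.

\begin{proposition}\label{prop-bubble}
Let $k<k_1<\kappa$. There are $\Lambda>0$ and a nonempty open subset $\mathcal U$ of the unit ball of $\R^N$ such that for every $q\in\mathcal U$ there exists $V\in C^\infty(\R^n,\R^N)$ with the following properties:
\begin{itemize}
\item[(i)] $|P(V)|\le k_1|DV|^2$ in $\R^n$;
\item[(ii)] for large $|x|$, $V(x)$ is a constant vector times $|x|^{2-n}$;
\item[(iii)] $|V(0)|>1$, and $q+V(\R^n)$ is relatively compact in $\mathcal U$.
\end{itemize}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem-curve} to each pair from Lemma~\ref{lem-finite}, with a common radius $R$. As there are finitely many pairs, all of the following choices can be made uniformly. Fix $\xi_0\in C_c^\infty(B_{2R},\R^n)$ with $\xi_0(x)=x$ in $B_R$. Fix a radial function $\varphi\in C_c^\infty(B_{3R},[0,1])$ with $\varphi=1$ in $B_{2R}$. Choose $\delta'\in(0,\delta)$ such that $\delta'|\Delta\varphi|\le k|D\gamma|^2$, and set
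\[
\mathcal U=\mathcal A\times\{q'\in\R^n\times\mathcal Z:|q'|<\delta'\}.
\]
Next choose $\eps$ as in Corollary~\ref{cor-flux}, with $\eps|\xi_0|<\delta'/2$, and let $y,\sigma,\tau$ be the maps defined there. By Lemma~\ref{lem-alg}, the equation $\zeta_0Dy=\tau$ is solvable at each point of $B_R$, and the linear map $\zeta\mapsto\zeta Dy$ has constant rank there. The solution of least norm therefore defines a map $\zeta_0\in C_c^\infty(B_R,\mathcal Z)$. Finally choose $\Lambda$ so large that
\[
\Lambda^{-1}|\zeta_0|<\delta'/2,\qquad\Lambda^{-1}|\Delta\zeta_0|\le(k_1-k)|Dy|^2 .
\]

Given $q=(w,q')\in\mathcal U$, select a pair $(e,c)$ with $w+c([0,\ell])\subset\mathcal A$ and put
\[
V=(\gamma,\ \eps\xi_0,\ \Lambda^{-1}\zeta_0)-\varphi\cdot(0,q').
\]
In $B_{2R}$ the second term is constant. Since $(ED\gamma,\eps D\xi_0)+\zeta_0Dy=\sigma$, we find there $P(V)=-(\diverg\sigma,\Lambda^{-1}\Delta\zeta_0)$. Outside $B_{2R}$ the map $V$ is radial, so $DV$ has rank at most one and $P(V)=(0,q')\Delta\varphi$. In both regions (i) follows from our choices, and (ii) is clear.

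The first component of $q+V$ lies in $w+c([0,\ell])$. The remaining components equal $(\eps\xi_0,\Lambda^{-1}\zeta_0)$ in $B_{2R}$ and $(1-\varphi)q'$ outside. Since also $|V(0)|\ge|c(\ell)|>1/k>1$, this proves (iii).
\end{proof}

\subsection{Iteration}

Fix $q_0\in\mathcal U$. A pair $(u,b)$ with $u\in C^\infty(\R^n,\mathcal U)$ and $b\in C^\infty(\R^n\times\R^{N\times n},\R^N)$ is called \emph{admissible} if $u-q_0$ has compact support in $\Omega$ and
\[
P(u)=b(x,Du)\quad\text{in }\R^n,\qquad\sup_{x,z}\big(|b(x,z)|-\kappa|z|^2\big)<1 .
\]
We now insert a bubble in such a way that, for gradients of moderate size, $b$ changes only slightly.

\begin{lemma}\label{lem-insert}
Let $(u,b)$ be admissible, let $B\subset\Omega$ be a ball, $j\in\N$ and $\eta>0$. Then there is an admissible pair $(\tilde u,\tilde b)$ with
\[
\osc_B\tilde u>1,\qquad\|\tilde u-u\|_{W^{1,2}(\Omega)}<\eta,\qquad\|\tilde b-b\|_{C^j(\R^n\times\{|z|\le j\})}<\eta .
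\]
\end{lemma}

\begin{proof}
We may assume that $B$ is centered at $0$. Let $V$ be given by Proposition~\ref{prop-bubble} for $q=u(0)$. For $r>0$ put $V_r=V(\cdot/r)$ and $v_r=u+V_r$. As $r\to0$ we have $V_r\to0$ in $C^\infty_{\rm loc}(\R^n\setminus\{0\})$ and in $W^{1,2}(B)$. For every smooth $w$,
\begin{equation}\label{expand}
P(v_r+w)=-\bE\Delta w+H_r(x,Dw),
\end{equation}
where
\[
H_r(x,p)=P(u)+P(V_r)-2Q(Du,DV_r)-2Q(Dv_r,p)-Q(p,p).
\]
Property (i) is scale invariant. For $|p|\le1$ it gives
\begin{equation}\label{Hbound}
|H_r(x,p)|\le k_1|DV_r|^2+C(1+|DV_r|)
\end{equation}
with $C$ independent of $r$. Since $k_1<\kappa$, we can fix $T\ge\max\{j,\|Du\|_\infty+1\}$, independent of $r$, such that
\begin{equation}\label{Hlarge}
|H_r(x,p)|\le\kappa|Dv_r(x)+p|^2\qquad\text{if }|p|\le1\text{ and }|Dv_r(x)|\ge4T .
\end{equation}
Let $\chi\in C^\infty(\R^{N\times n},[0,1])$ satisfy $\chi=1$ for $|z|\le T$ and $\chi=0$ for $|z|\ge2T$, and define
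\[
b_0(x,z)=\chi(z)b(x,z),\qquad\theta_r=\chi(Dv_r/4),\qquad G_r(x,p)=\theta_r(x)\big[H_r(x,p)-b_0(x,Dv_r(x)+p)\big].
\]

\emph{A corrector.} On the support of $\theta_r$ we have $|DV_r|\le9T$. By \eqref{Hbound} and the definition of $H_r$, there is therefore a constant $C_1$, independent of $r$, such that $|G_r|+|D_pG_r|\le C_1$ for $x\in B$ and $|p|\le1$. For $x\ne0$ we have $G_r(x,0)\to P(u)-b(x,Du)=0$ as $r\to0$. Hence $G_r(\cdot,0)\to0$ in $L^{2n}(B)$.

The solution of $\bE\Delta w=F$ in $B_\rho$ with $w=0$ on $\partial B_\rho$ lies in $W^{2,2n}(B_\rho)\subset C^{1,1/2}(\overline B_\rho)$ when $F$ is bounded, and by scaling
\[
\|Dw\|_\infty\le C\rho^{1/2}\|F\|_{L^{2n}(B_\rho)}\le C_2\,\rho\,\|F\|_\infty .
\]
Fix $\rho$ with $B_\rho\subset B$ and $C_1C_2\rho\le\frac12$. The contraction principle, applied to the set of $w\in C^1(\overline B_\rho,\R^N)$ with zero boundary values and $|Dw|\le1$, yields a solution $w_r$ of
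\[
\bE\Delta w_r=G_r(x,Dw_r)\quad\text{in }B_\rho,\qquad\|Dw_r\|_\infty\le2C\rho^{1/2}\|G_r(\cdot,0)\|_{L^{2n}(B_\rho)}\longrightarrow0 .
\]
By Schauder theory $w_r$ is smooth in $B_\rho$. For $x$ in a compact subset of $B_\rho\setminus\{0\}$ and $|p|\le1$, each derivative of $G_r$ is bounded uniformly for small $r$. The same then holds for the derivatives of $w_r$. Consequently $w_r\to0$ in $C^\infty_{\rm loc}(B_\rho\setminus\{0\})$.

On the support of $1-\theta_r$ we have $|Dv_r|\ge4T$, and so $|Dv_r+Dw_r|\ge3T$ and $\chi(Dv_r+Dw_r)=0$. For small $r$ this support lies in $B_{\rho/4}$. Thus \eqref{expand} becomes
\begin{equation}\label{exact}
P(v_r+w_r)=b_0(x,Dv_r+Dw_r)+h_r|Dv_r+Dw_r|^2\quad\text{in }B_\rho,\qquad h_r:=\frac{(1-\theta_r)H_r(x,Dw_r)}{|Dv_r+Dw_r|^2}.
\end{equation}
Here $h_r$ is understood to be zero outside the support of $1-\theta_r$. It is smooth on $\R^n$, and $|h_r|\le\kappa$ by \eqref{Hlarge}.

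\emph{The new pair.} Take $\psi\in C_c^\infty(B_{3\rho/4},[0,1])$ with $\psi=1$ on $B_{\rho/2}$, and put
\begin{gather*}
\tilde u=u+\psi\,(V_r+w_r),\qquad g_r=P(\tilde u)-b_0(x,D\tilde u)-h_r|D\tilde u|^2,\\
\tilde b(x,z)=\chi(z)b(x,z)+(1-\chi(z))\,h_r(x)|z|^2+g_r(x).
\end{gather*}
Since $\chi(D\tilde u)=0$ on the support of $h_r$, we have $P(\tilde u)=\tilde b(x,D\tilde u)$. The function $g_r$ vanishes in $B_{\rho/2}$ by \eqref{exact}, and it vanishes outside $B_{3\rho/4}$ because $|Du|<T$. In the remaining annulus $\tilde u\to u$ in $C^\infty$. Hence $g_r\to0$ in $C^j(\R^n)$. As $\tilde b-b=g_r$ for $|z|\le T$, we obtain the estimate for $\tilde b-b$. The growth bound required for admissibility holds for small $r$, since $|h_r|\le\kappa$ and $\tilde b-g_r$ is a convex combination of $b$ and $h_r|z|^2$.

Clearly $\tilde u\to u$ in $W^{1,2}$. Furthermore $\tilde u=q+V_r+o(1)$ uniformly for $|x|\le\sqrt r$, and $\tilde u=u+o(1)$ uniformly for $|x|\ge\sqrt r$. The ranges of $q+V$ and of $u$ are relatively compact in $\mathcal U$, so $\tilde u$ takes values in $\mathcal U$ for small $r$. Finally, $\tilde u(0)\to q+V(0)$, while $\tilde u(x_1)\to u(x_1)$ for any fixed $x_1\in B\setminus\{0\}$. Choosing $x_1$ with $|u(x_1)-q|<|V(0)|-1$, we get $\osc_B\tilde u>1$ for small $r$.
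\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-every}]
Enumerate the balls in $\Omega$ with rational center and radius as $B^1,B^2,\dots$. Starting from the admissible pair $(q_0,0)$, we obtain $(u_j,b_j)$ by applying Lemma~\ref{lem-insert} to the previous pair, with $B^j$, $j$ and some $\eta_j\le2^{-j}$. After step $j$ we choose two small balls $X_j,Y_j\subset B^j$ with $|(u_j)_{X_j}-(u_j)_{Y_j}|>1$. At each step we take $\eta_j$ so small that the finitely many strict inequalities $|(u_j)_{X_i}-(u_j)_{Y_i}|>1$, $i<j$, remain valid.

Then $u_j$ converges in $W^{1,2}$ to a map $u\in q_0+W^{1,2}_0(\Omega,\R^N)$ with $|u|\le1$. The maps $b_j$ converge in $C^\infty_{\rm loc}$ to a smooth $b$ with $|b|\le1+\kappa|z|^2$. Along a subsequence $b_j(x,Du_j)\to b(x,Du)$ almost everywhere. The convergence also holds in $L^1(\Omega)$, because $1+\kappa|Du_j|^2$ converges in $L^1(\Omega)$. Since $A(u_j)Du_j\to A(u)Du$ in $L^2$, the limit $u$ is a weak solution. It satisfies $|(u)_{X_i}-(u)_{Y_i}|\ge1$ for all $i$, and every ball in $\Omega$ contains some $B^i$.

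To make $A$ bounded together with its derivatives, we multiply $\zeta$ in \eqref{defA} by a compactly supported cut-off function of $\zeta$ which equals $1$ for $|\zeta|\le1$. This affects neither the solution nor the identity $A(u)z\cdot z=|z|^2$.
\end{proof}

\section{The proof of Theorem~\ref{thm-end}}

The only new ingredient is the following lemma. The rest is a standard blow-up argument, which we include to show that \eqref{half} is not needed elsewhere.

\begin{lemma}[Caccioppoli inequality]\label{lem-cacc}
Under the assumptions of Theorem~\ref{thm-end}, for every ball $B_r(x)\subset\Omega$ and every $p\in\R^N$ with $|p|\le M$,
\[
\int_{B_{r/2}(x)}|Du|^2\,dx\le C\int_{B_r(x)}\Big(1+\frac{|u-p|^2}{r^2}\Big)dx,\qquad C=C(\nu,L,M).
\]
\end{lemma}

\begin{proof}
Put $t=\nu/(400L)$, so that \eqref{endcond} reads $L_2M\le\frac\nu2(1+\frac t4)$. Let $\psi(w)=\chi(|w|)w$, where $\chi$ is smooth, $0\le\chi\le1$, $|\chi'|\le3$, $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. Then $|\psi|\le1$ and $\psi$ is $4$-Lipschitz. Define
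\[
\Phi(w)=w-p\quad\text{if }|p|<\frac M2,\qquad\Phi(w)=w-p+tM\psi\Big(\frac{w+p}M\Big)\quad\text{if }|p|\ge\frac M2 .
\]
In both cases $\Phi(p)=0$, and so $|\Phi(w)|\le2|w-p|$. We claim that for $|w|\le M$
\begin{equation}\label{coerc}
a(x,w,z)\cdot D\Phi(w)z-b(x,w,z)\cdot\Phi(w)\ge\tfrac14\nu t\,|z|^2-C(1+|z|).
\end{equation}
By (H1) and (H2) we have $a\cdot z\ge\nu|z|^2-L|z|$. It suffices to compare the coefficients of $|z|^2$ in three cases.
\begin{itemize}
\item If $|p|<M/2$, then $|\Phi|\le\frac32M$. The coefficient is at least $\nu-\frac34\nu(1+\frac t4)\ge\frac14\nu t$.
\item If $|p|\ge M/2$ and $|w+p|\le M/2$, then $D\Phi=(1+t)I$ and $|\Phi|\le(2+\frac t2)M$. The coefficient is at least $\nu(1+t)-\nu(1+\frac t4)^2\ge\frac14\nu t$.
\item If $|p|\ge M/2$ and $|w+p|>M/2$, the parallelogram law gives $|w-p|\le\frac{\sqrt{15}}2M\le\frac{31}{16}M$. The coefficient is at least
\[
\nu-4tL-\nu\big(1+\tfrac t4\big)\big(\tfrac{31}{32}+\tfrac t2\big)\ge\nu\big(\tfrac1{32}-\tfrac1{100}-t\big)\ge\tfrac14\nu t .
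\]
\end{itemize}
We test \eqref{sys} with $\eta^2\Phi(u)$, where $\eta$ is a standard cut-off function for $B_{r/2}(x)\subset B_r(x)$. The assertion follows from \eqref{coerc} and Young's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-end}]
Lemma~\ref{lem-cacc} with $p=(u)_{x,r}$, the Sobolev--Poincar\'e inequality and Gehring's lemma \cite[Chapter V]{Gi83} give an exponent $q>2$ with
\[
\Big(\fint_{B_{r/2}(x)}(1+|Du|)^q\,dx\Big)^{2/q}\le C\fint_{B_r(x)}(1+|Du|^2)\,dx\qquad\text{for }B_r(x)\subset\Omega .
\]
Put $s=\frac\alpha2(1-\frac2q)$ and
\[
\Psi(x,r)=\fint_{B_r(x)}|Du-(Du)_{x,r}|^2\,dx,\qquad\tilde\Psi(x,r)=\Psi(x,r)+r^s .
\]
Fix $\Omega'\Subset\Omega$ and $H\ge1$. Suppose that $|(Du)_{x,r}|\le H$ and $\tilde\Psi(x,r)\le1$, and let $\omega=\min\{1,(r+|u-(u)_{x,r}|)^\alpha\}$. The inequalities of Jensen and Poincar\'e give $\fint_{B_r(x)}\omega\le Cr^\alpha$. Since $\omega\le1$, H\"older's inequality then yields
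\begin{equation}\label{small}
\fint_{B_{r/2}(x)}(1+|Du|^2)\,\omega\,dx\le Cr^{2s},
\end{equation}
where $C$ may depend on $H$.

\emph{Excess decay.} We claim that there is $C_*=C_*(n,N,L/\nu)$ such that for each $\theta\in(0,\frac14)$ there is $\eps>0$ with
\begin{equation}\label{decay}
x\in\Omega',\quad|(Du)_{x,r}|\le H,\quad\tilde\Psi(x,r)\le\eps\quad\Longrightarrow\quad\Psi(x,\theta r)\le C_*\theta^2\,\tilde\Psi(x,r).
\end{equation}
Suppose that this fails along balls $B_{r_k}(x_k)$ with $\lambda_k^2:=\tilde\Psi(x_k,r_k)\to0$. Write $p_k=(u)_{x_k,r_k}$, $Z_k=(Du)_{x_k,r_k}$ and
\[
v_k(y)=\frac{u(x_k+r_ky)-p_k-r_kZ_ky}{r_k\lambda_k},\qquad A_k(y)=\int_0^1D_za\big(x_k,p_k,Z_k+t\lambda_kDv_k(y)\big)\,dt .
\]
Along a subsequence $(x_k,p_k,Z_k)$ converges, $v_k\to v$ weakly in $W^{1,2}(B_1)$ and strongly in $L^2(B_1)$, and $\fint_{B_1}|Dv|^2\le1$. By (H1) we may also assume that $A_k$ converges boundedly and almost everywhere to a constant $A_\infty$ with the bounds of (H1) and (H2). For $\varphi\in W^{1,2}_0\cap L^\infty(B_{1/2},\R^N)$ the system reads
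\begin{equation}\label{resc}
\int A_kDv_k\cdot D\varphi\,dy=\int F_k\cdot D\varphi\,dy+\int f_k\cdot\varphi\,dy .
\end{equation}
Here $F_k=\lambda_k^{-1}[a(x_k,p_k,Du)-a(\cdot,u,Du)]$ and $f_k=r_k\lambda_k^{-1}b(\cdot,u,Du)$ are evaluated at $x_k+r_ky$. Since $u$ is bounded, we have $r_k\lambda_k(1+|v_k|)\le C(r_k+|u-p_k|)\le C\omega$. Thus (H3), (B) and \eqref{small} give
\[
\int_{B_{1/2}}\big(|F_k|^2+|f_k|(1+|v_k|)\big)\,dy\le C\lambda_k^{-2}r_k^{2s}\le Cr_k^s\longrightarrow0 .
\]
It follows that $\diverg(A_\infty Dv)=0$ in $B_{1/2}$. So $v$ is smooth there, and $\fint_{B_\theta}|Dv-(Dv)_{B_\theta}|^2\le C'\theta^2$ with $C'=C'(n,N,L/\nu)$. Now insert $\varphi=\eta^2(v_k-v)$, $\eta\in C_c^\infty(B_{1/2})$, into \eqref{resc}. The right-hand side tends to zero. So do the term containing $D\eta$ and the integral $\int\eta^2A_kDv\cdot D(v_k-v)$. By (H2) we conclude that $Dv_k\to Dv$ in $L^2(B_{1/4})$. Hence $\limsup\lambda_k^{-2}\Psi(x_k,\theta r_k)\le C'\theta^2$, which is a contradiction for $C_*=2C'$.

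\emph{Conclusion.} Fix $\theta$ with $C_*\theta^2+\theta^s\le\theta^{s/2}$. The conclusion of \eqref{decay} then implies $\tilde\Psi(x,\theta r)\le\theta^{s/2}\tilde\Psi(x,r)$. Moreover $|(Du)_{x,\theta r}-(Du)_{x,r}|\le\theta^{-n/2}\Psi(x,r)^{1/2}$. Therefore, if $|(Du)_{x,r}|<H/2$ and $\tilde\Psi(x,r)<\eps'$ for a sufficiently small $\eps'$, induction gives $\tilde\Psi(x,\theta^ir)\le\theta^{is/2}\eps'$ for all $i$. These two conditions are open in $x$. By Campanato's criterion, $Du$ is H\"older continuous near any point where they hold. By Lebesgue's theorem they hold at almost every point of $\Omega$, for suitable $\Omega'$, $H$ and $r$.
\end{proof}

\section{The proof of Theorem~\ref{thm-crit}}

\subsection{The energy balance on isolated balls}

Replacing $u$ by $u/M$ and dividing the system by $\nu M^{n-1}$, we may assume $M=\nu=1$ and $L_2=\kappa\in(0,1)$, with a new value of $L$. We treat both assertions together. For the interior assertion we put $O=\Omega$. For the global one we put $O=\R^n$. In that case we extend $u_0$ to a Lipschitz map on $\R^n$ and compose it with the projection onto the closed unit ball, which does not change its trace. We then set $u=u_0$ outside $\Omega$. In both cases $u\in W^{1,n}_{\rm loc}(O,\R^N)$ and $|u|\le1$.

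In $\Omega$ we define
\[
\sigma=a(\cdot,u,Du),\qquad\varrho=\sigma\cdot Du+L+1+L/\kappa,\qquad h=b(\cdot,u,Du)/\varrho .
\]
In $O\setminus\Omega$ we put $\sigma=0$, $\varrho=1+|Du_0|^n$ and $h=0$. Let $d\mu=\varrho\,dx$. By (C),
\begin{equation}\label{mu}
\varrho\ge1+|Du|^n,\qquad|h|\le\kappa,\qquad|\varrho-\sigma\cdot Du|\le C,\qquad|\sigma|\le C\varrho^{1-1/n},
\end{equation}
and the system reads $\int\sigma\cdot D\varphi\,dx=\int h\cdot\varphi\,d\mu$. In this section constants depend only on $n,N,L,\kappa$, and in the global case also on $\Omega$ and on the Lipschitz constant of $u_0$.

Given $\eta,\eps\in(0,1)$, we call a ball $B$ \emph{isolated} if
\[
5B\subset O,\qquad\mu(5B)\le\eps^n,\qquad\mu(5B\setminus B)\le\eta\,\mu(B).
\]

\begin{lemma}\label{lem-bal}
There are constants $C_0$ and $\eps_0>0$ such that, for $\eps\le\eps_0$, every isolated ball satisfies
\[
\Big|\mu(B)-\int_Bh\cdot\big(u-(u)_B\big)\,d\mu\Big|\le C_0\,(\eta^{1/n}+\eps)\,\mu(B).
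\]
\end{lemma}

\begin{proof}
Let $r$ be the radius of $B$ and let $T=5B\setminus\overline B$. Since $\varrho\ge1$, we have $r\le C\eps$ and $|2B|\le|T|\le\mu(T)\le\eta\mu(B)$. Put $w=(u)_T$ if $2B\subset\Omega$, and $w=u_0$ otherwise. In the second case the uniform exterior cone condition gives $|T\setminus\Omega|\ge|T|/C$ if $\eps_0$ is small, and $u-w$ vanishes on $T\setminus\Omega$. In both cases Poincar\'e's inequality on the annulus $T$ yields
\begin{equation}\label{poinc}
\int_T|u-w|^n\,dx\le Cr^n\mu(T).
\end{equation}
Poincar\'e's inequality on $5B$ gives $|(u)_B-(u)_T|\le C\eps$. Together with \eqref{poinc} and $\osc_{5B}w\le Cr$, this shows that $|w-(u)_B|\le C\eps$ on $B$.

Let $\chi\in C_c^\infty(2B,[0,1])$ with $\chi=1$ on $B$ and $|D\chi|\le2/r$. The function $\chi(u-w)$ is an admissible test function, so
\[
\int\chi\,\sigma\cdot Du\,dx-\int\chi\,\sigma\cdot Dw\,dx+\int_T\sigma\cdot\big((u-w)\otimes D\chi\big)\,dx=\int\chi\,h\cdot(u-w)\,d\mu .
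\]
By \eqref{mu}, the first integral differs from $\mu(B)$ by at most $\mu(T)+C|2B|\le C\eta\mu(B)$. The second is bounded by $C\mu(2B)^{1-1/n}|2B|^{1/n}\le C\eta^{1/n}\mu(B)$. By H\"older's inequality and \eqref{poinc}, the third is bounded by $C\mu(T)\le C\eta\mu(B)$. The right-hand side differs from $\int_Bh\cdot(u-(u)_B)\,d\mu$ by at most $2\mu(T)+C\eps\mu(B)$.
\end{proof}

\subsection{Nonexistence of isolated balls}

\begin{proposition}\label{prop-noiso}
There are $\eta,\eps\in(0,1)$, depending only on the quantities listed above, for which no ball is isolated.
\end{proposition}

\begin{proof}
By Poincar\'e's inequality there is a constant $C_1$ with
\begin{equation}\label{means}
|(u)_{B'}-(u)_{B''}|\le C_1\,\mu(\hat B)^{1/n}
\end{equation}
whenever $B',B''\subset\hat B\subset O$ are balls and the radii of $B'$ and $B''$ are at least one tenth of that of $\hat B$. Put
\[
c=\frac{1-\kappa}2,\qquad c_1=\frac{c^4}{32},\qquad\delta=\frac{c_1}{32}.
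\]
We choose first $\eta\le\delta$ and then $\eps\le\eps_0$ such that
\begin{equation}\label{choice}
C_0(\eta^{1/n}+\eps)\le\delta,\qquad C_1\,\eps\sum_{i\ge0}(1+\eta)^{-i/n}\le\frac c4 .
\end{equation}
Suppose that the family $\mathcal F$ of isolated balls is not empty.

\emph{Step 1: The direction of the inhomogeneity.} For $B\in\mathcal F$ let $Q_B=\mu(B)^{-1}\int_Bh\,d\mu$. By Lemma~\ref{lem-bal}, for every $p\in\R^N$,
\begin{equation}\label{bal}
\Big|\frac1{\mu(B)}\int_B\big(1-h\cdot(u+p)\big)\,d\mu+Q_B\cdot\big((u)_B+p\big)\Big|\le\delta .
\end{equation}
Taking $p=0$ we find $-Q_B\cdot(u)_B\ge1-\kappa-\delta\ge c$. Hence $c\le|Q_B|\le1$, and the unit vector $e_B=Q_B/|Q_B|$ satisfies $-e_B\cdot(u)_B\ge c$. Therefore
\[
d:=\inf_{B\in\mathcal F}\big(-e_B\cdot(u)_B\big)\in[c,1].
\]
We fix an arbitrary $B\in\mathcal F$, of radius $r$, and write $e=e_B$. We shall prove that
\begin{equation}\label{goal}
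-e\cdot(u)_B\ge d+\frac{c_1}2 ,
\end{equation}
which contradicts the definition of $d$.

\emph{Step 2: A covering.} Let $G$ be the set of Lebesgue points $x\in B$ of $u$ with $e\cdot u(x)>-d/2$. We claim that each $x\in G$ is the center of a ball $B'\in\mathcal F$ with
\begin{equation}\label{sub}
B'\subset2B,\qquad e\cdot(u)_{B'}>-\frac{3d}4 .
\end{equation}
Consider $D_j=B_{5^{-j}r}(x)$ for $j\ge1$. Then $5D_j\subset2B$, and in particular $\mu(5D_j)\le\eps^n$. Since $e\cdot(u)_B\le-d$, \eqref{means} and \eqref{choice} give $e\cdot(u)_{D_1}\le-3d/4$. As $(u)_{D_j}\to u(x)$, there is a largest index $j_0$ with $e\cdot(u)_{D_{j_0}}\le-3d/4$. If none of the balls $D_j$ with $j>j_0$ were isolated, we would have $\mu(D_j)\le(1+\eta)^{-1}\mu(D_{j-1})$ for all $j>j_0$. This would imply
\[
|u(x)-(u)_{D_{j_0}}|\le C_1\sum_{j\ge j_0}\mu(D_j)^{1/n}\le C_1\eps\sum_{i\ge0}(1+\eta)^{-i/n}\le\frac d4 ,
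\]
which is impossible for $x\in G$. This proves the claim.

By Vitali's covering lemma there are at most countably many disjoint balls $B^i\in\mathcal F$ satisfying \eqref{sub} such that $G\subset\bigcup_i5B^i$. Let $U=\bigcup_iB^i$. Because $B$ and all $B^i$ are isolated,
\begin{equation}\label{cover}
\mu(U\setminus B)\le\eta\,\mu(B),\qquad\mu(G\setminus U)\le\eta\sum_i\mu(B^i)\le\eta\,\mu(2B)\le2\eta\,\mu(B).
\end{equation}

\emph{Step 3: The improvement.} Consider the function
\[
f=1-h\cdot(u+de)-(c_1-\delta),\qquad\text{which satisfies }|f|\le4 .
\]
Almost everywhere in $B\setminus G$ we have $|u+de|^2=|u|^2+2d\,e\cdot u+d^2\le1$. Hence $f\ge1-\kappa-c_1\ge0$ there.

For each ball $B^i$ we have $e_{B^i}\cdot(u)_{B^i}\le-d$ by the definition of $d$, whereas $e\cdot(u)_{B^i}>-3d/4$. Since $|(u)_{B^i}|\le1$, this forces $|e-e_{B^i}|\ge d/4$, that is, $e\cdot e_{B^i}\le1-d^2/32$. Consequently
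\[
-Q_{B^i}\cdot\big((u)_{B^i}+de\big)\ge|Q_{B^i}|\,d\,(1-e\cdot e_{B^i})\ge\frac{c\,d^3}{32}\ge c_1 .
\]
By \eqref{bal} with $p=de$, applied to $B^i$, we obtain $\int_{B^i}f\,d\mu\ge0$. With \eqref{cover} it follows that
\[
\int_Bf\,d\mu=\int_Uf\,d\mu+\int_{B\setminus(U\cup G)}f\,d\mu+\int_{G\setminus U}f\,d\mu-\int_{U\setminus B}f\,d\mu\ge-12\eta\,\mu(B).
\]
Finally we apply \eqref{bal} with $p=de$ to $B$ itself and find
\[
|Q_B|\,\big(-e\cdot(u)_B-d\big)=-Q_B\cdot\big((u)_B+de\big)\ge c_1-2\delta-12\eta\ge\frac{c_1}2 .
\]
Since $|Q_B|\le1$, this proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-crit}]
The density $\varrho$ is integrable in $\Omega$ and bounded in $O\setminus\Omega$. So there is $r_0>0$ such that $\mu(B_r(x))\le\eps^n$ for all balls $B_r(x)\subset O$ with $r\le r_0$. By Proposition~\ref{prop-noiso}, each of these balls satisfies
\[
\mu(B_{r/5}(x))\le(1+\eta)^{-1}\mu(B_r(x)).
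\]
Define $\beta>0$ by $5^{n\beta}=1+\eta$. Iteration gives $\int_{B_r(x)}|Du|^n\,dx\le C'r^{n\beta}$ for small $r$, uniformly for $x$ in compact subsets of $O$. By Morrey's Dirichlet growth theorem, $u\in C^{0,\beta}_{\rm loc}(O,\R^N)$. This proves both assertions.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-2d}]
We use \cite[Theorem 6.2]{B10} with $p=2$, which is the statement of the corollary under the stronger hypothesis $2L_2M<\nu$.

Conditions (H1), (H2) and (B) imply (C) for $n=2$, with any $\nu'<\nu$ in place of $\nu$ and with a larger $L$. By Theorem~\ref{thm-crit}, $u$ is continuous in $\overline\Omega$. Choose $\phi\in C_c^\infty(\R^2,\R^N)$ with $\|u-\phi\|_{L^\infty(\Omega)}\le M':=\nu/(8L_2)$. Let $\Pi$ be the projection of $\R^N$ onto the closed ball of radius $M$. Then $v=u-\phi$ solves the system with
\[
\tilde a(x,v,z)=a\big(x,v+\phi(x),z+D\phi(x)\big),\qquad\tilde b(x,v,z)=b\big(x,\Pi(v+\phi(x)),z+D\phi(x)\big).
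\]
This system satisfies (H1)--(H3) and (B) with the same $\nu$ and $\alpha$, with $2L_2$ in place of $L_2$, and with a larger $L$. Since $2(2L_2)M'<\nu$, the cited theorem gives $v\in C^{1,\alpha}(\overline\Omega,\R^N)$.
\end{proof}

\section{Extensions and open questions}\label{sec-ext}

\subsection{Autonomous systems with purely quadratic growth}

The proof of Theorem~\ref{thm-every} works unchanged with the bound $|b|\le a_0+\kappa|z|^2$, for any $a_0>0$. Take $a_0=\kappa\eps^2/4$ and adjoin to $u$ the $n$ harmonic components $u''(x)=\eps x$. Let $\chi$ be a cut-off function on $\R^{n\times n}$ with values in $[0,1]$, $\chi(\eps I)=1$, and $\chi(z'')=0$ for $|z''|\le\eps/2$. Replacing $b(x,z)$ by $\chi(z'')\,b(u''/\eps,z)$, we obtain a smooth system without $x$-dependence whose inhomogeneity is bounded by $\kappa(|z|^2+|z''|^2)$. The everywhere discontinuous solution $(u,u'')$ has affine boundary values and is bounded by $1+O(\eps)$. Thus the threshold $\frac12$ is the same for autonomous systems without a constant term in (B).

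\subsection{The equality case in the plane}

For $s>0$ let $\phi(x)=s\log\log(1/|x|)$ in $B_{1/2}\subset\R^2$, and let $u=(\cos\phi,\sin\phi)$. For $s=1$ this is the example of \cite{F73}. The map $u$ has finite energy and is discontinuous at the origin. Since $\Delta\phi=-|D\phi|^2/s$, it satisfies $|\Delta u|=(1+s^{-2})^{1/2}|Du|^2$. So for $n=2$ Theorem~\ref{thm-crit} fails under the condition $L_2M\le\kappa\nu$ for every $\kappa>1$. Our argument does not decide the case $L_2M=\nu$ for non-diagonal systems in the plane.

\subsection{The number of components and the ellipticity ratio}

Starting from Theorem~\ref{thm-K} with $n=3$ and adding dummy variables and components, we obtain singular sets of positive measure for all $n\ge3$, $N\ge4$ and $\kappa>\frac12$. We do not know the optimal constant for $N\in\{2,3\}$.

By Theorem~\ref{thm-end}, the ratio $L/\nu$ in any counterexample must tend to infinity as $\kappa\searrow\frac12$. It would be interesting to find the optimal constant as a function of this ratio. We also do not know whether a solution can be discontinuous everywhere when $L_2M<\nu$ and the principal part is symmetric.

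\end{document}
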